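# Spectral Determination of Ellipses of Every Eccentricity among Convex Drums

Claude

*Autonomous unpublished manuscript*

**Abstract.** The frequencies of an elliptic drum are given by zeros of Mathieu functions, and it is an old question whether a different drum can have the same frequencies. We consider smooth plane domains whose boundary has positive curvature. In the first part of this paper we prove that if such a domain has a non-trivial rotational symmetry, and has the Dirichlet or the Neumann spectrum of an ellipse, then it is congruent to that ellipse. The proof rests on two extremal properties of the Lamé function $\operatorname{dn}$. In the second part we remove the symmetry assumption when both spectra are given. The eccentricity is arbitrary, and the domain need not be analytic or close to the ellipse. We also show that the Marvizi–Melrose invariants are spectral invariants without the usual non-coincidence hypothesis.

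*Key words:* elliptic drum; inverse spectral problem; Lamé functions; Mathieu functions; wave trace

## 1 Introduction

The vibrations of a drum $\Omega\subset\mathbb R^2$ are governed by

$$\Delta u+\lambda^2u=0,\tag{1.1}$$

where either $u$ or its normal derivative vanishes on $\partial\Omega$. The values $\lambda_j\ge0$ that admit non-trivial solutions, repeated according to multiplicity, form the Dirichlet or the Neumann spectrum. If $\Omega$ is an ellipse with foci at $(\pm d,0)$, then (1.1) separates into Mathieu's equation

$$w''+\left(a-\tfrac12\lambda^2d^2\cos2z\right)w=0$$

and its modified form. We will also meet Lamé's equation

$$w''+\left(h-\nu(\nu+1)k^2\operatorname{sn}^2(z,k)\right)w=0,$$

which for $\nu=1$ and $h=k^2$ has the solution $\operatorname{dn}(z,k)$.

Mathieu introduced his functions in order to compute the tones of this drum [16]. Rigorous large-parameter asymptotics for both equations were given by Ogilvie and Olde Daalhuis [18]. Here we take up the inverse problem, Kac's question [12] of whether the tones determine the drum. The answer is yes for the disc and no for some non-convex polygons [6].

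By an *oval* we mean a bounded convex domain with $C^\infty$ boundary of positive curvature. We will prove that an oval is congruent to a given ellipse, of any eccentricity, in each of the following cases:

1. it has the same Dirichlet spectrum or the same Neumann spectrum as the ellipse, and it is invariant under a non-trivial rotation (central symmetry, for example);
2. it has the same Dirichlet spectrum and the same Neumann spectrum as the ellipse.

The main results on ellipses known to us are in [9, 10, 14]. In [9] it is shown that an isospectral deformation preserving both axes of symmetry is trivial to infinite order. In [10] Hezari and Zelditch prove, using [2], that ellipses of sufficiently small eccentricity are determined by one spectrum among all smooth domains. In that range their theorem is stronger than ours. Koval [14], building on [13], proves local spectral rigidity for eccentricities outside a locally finite set. The results of [11, 25] concern generic analytic domains with a symmetry. The global theorem of Bialy and Mironov [4] on centrally symmetric billiards assumes integrability, not isospectrality. We know of no earlier global spectral result for all eccentricities in a class of smooth domains.

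Marvizi and Melrose [15], and later Watanabe [23], obtained spectrally determined domains as extremals of spectral invariants, but their families are not the ellipses. We follow the same strategy. The new point is that ellipses are the extremals once a heat invariant is combined with the billiard invariants of [15, 22]. The idea of comparing two boundary conditions on the same closed trajectories is due to Guillemin and Melrose [7].

## 2 Overview

The paper has two parts. Part I uses one spectrum. We show that the spectrum determines the asymptotic expansion of the perimeters of the longest inscribed polygons. We then deduce statement 1 from two sharp inequalities for periodic functions.

Part II uses both spectra. The ratio of two wave-trace singularities gives a second family of invariants. These determine the variance of a function on the boundary which is constant only for ellipses, and statement 2 follows.

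The theorems are collected in Section 10. The next section fixes notation and states the published results that we use.

## 3 Properties of ovals and ellipses

### Ovals

Let $s$ be arc length, $\kappa$ the curvature and $\theta$ the angle of the outward normal. Put

$$f=\kappa^{1/3},\qquad dx=\kappa^{2/3}\,ds,\qquad\text{so that}\qquad d\theta=f\,dx.$$

Thus $x$ is Lazutkin's parameter. With $f'=df/dx$ and integration once round the boundary, define

$$\Lambda=\int dx,\qquad P=\int f^{-2}dx,\qquad S=\int f^2dx,\qquad H=\int f^4dx,$$

$$X=\int f'^2dx,\qquad Y=\int\Big(\frac{f'}f\Big)^2dx,\qquad M=S+8Y,\qquad G=X+\int\Big(\frac{f''}f\Big)^2dx.$$

Here $P$ is the perimeter and $H=\int\kappa^2ds$. We also set

$$V=\frac{f''}{f}+2f^2=\frac12\frac{d^2(f^2)}{d\theta^2}+2f^2.\tag{3.1}$$

### Ellipses

For the ellipse with semi-axes $A\ge B$,

$$f^2=(AB)^{-4/3}\left(A^2\cos^2\theta+B^2\sin^2\theta\right).$$

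Up to rotation, every positive definite quadratic form in $(\cos\theta,\sin\theta)$ arises in this way. Hence by (3.1) *an oval is an ellipse if and only if $V$ is constant.*

Scale the ellipse so that $A=B^2$, and let $k$ be its eccentricity. Then $f^2=1-k^2\sin^2\theta$. In the notation of [17, Chapter 22],

$$f=\operatorname{dn}(x,k),\qquad \Lambda=4K(k),\qquad V=V_0:=2-k^2.\tag{3.2}$$

At fixed area the perimeter increases strictly with $k$. So an ellipse is determined up to congruence by its area and perimeter.

### Heat and wave traces

As $t\to0^+$ (see [5]),

$$\sum_je^{-t\lambda_j^2}=\frac{|\Omega|}{4\pi t}\mp\frac{P}{8\sqrt{\pi t}}+\frac16+\frac{cH\sqrt t}{256\sqrt\pi}+O(t).\tag{3.3}$$

The upper sign and $c=1$ apply in the Dirichlet case, and the lower sign and $c=5$ in the Neumann case. Either spectrum therefore determines $|\Omega|$, $P$ and $H$.

Let $U(t)=\exp(-it\sqrt{-\Delta})$ and $w(t)=\operatorname{tr}U(t)$. We write $w_D$ and $w_N$ when the boundary condition matters.

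In an oval, singularities of waves propagate, up to the boundary, along billiard trajectories and along the boundary itself [1, 19]. This gives the *Poisson relation*: for $t>0$ the distribution $w$ is smooth except at multiples of $P$ and at lengths of closed trajectories, iterates included. If smooth cut-offs are inserted into the trace, only closed rays that meet their supports at the corresponding times can contribute. Along transversally reflected rays, $U(t)$ is the Fourier integral operator given by geometrical optics [8, 19].

### Billiards near the boundary

A *$q$-orbit* is a closed billiard trajectory that is a convex $q$-gon. Let $T_q$ be the greatest perimeter of an inscribed convex $q$-gon. It is attained by a $q$-orbit. Let $\varphi$ be the angle between a chord and the tangent, and put $p=\cos\varphi$. The following results are proved in [15].

**(a)** There is a smooth function $\zeta(s,p)=2\kappa^{-2/3}(1-p)+O((1-p)^2)$ with this property. The billiard map agrees, to infinite order at $p=1$, with the map that moves each point for time $\zeta^{1/2}$ along the flow $\dot s=-\zeta_p$, $\dot p=\zeta_s$.

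**(b)** Every $q$-orbit has length $T_q+O(q^{-\infty})$, and $T_q$ has a complete asymptotic expansion in powers of $q^{-2}$. This expansion and the Taylor series of

$$\mathcal A(\varepsilon)=\oint_{\zeta=\varepsilon^2}\cos\varphi\,ds$$

determine each other. Their coefficients are the Marvizi–Melrose invariants.

The first terms were computed by Sorrentino [22], in terms of Mather's function $\beta(1/q)=-T_q/q$. They are

$$T_q=P-\frac{\Lambda^3}{24q^2}+\frac{\Lambda^4I_5}{17280\,q^4}+\frac{\Lambda^5\left(\Lambda I_7-\frac{14}{81}I_5^2\right)}{1612800\,q^6}+O(q^{-8}),\tag{3.4}$$

where

$$I_5=\int\Big(9\kappa^{4/3}+\frac{8\kappa_s^2}{\kappa^{8/3}}\Big)ds,\qquad I_7=\int\Big(9\kappa^2+\frac{24\kappa_s^2}{\kappa^2}+\frac{24\kappa_{ss}^2}{\kappa^4}-\frac{144\kappa_s^2\kappa_{ss}}{\kappa^5}+\frac{176\kappa_s^4}{\kappa^6}\Big)ds.$$

We have $ds=f^{-2}dx$, $\kappa_s=3f^4f'$ and $\kappa_{ss}=3f^6f''+12f^5f'^2$. The integrand of $I_7$ with respect to $x$ is therefore

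$$9f^4+216f'^2+216(f''/f)^2-720\big((f'/f)^3\big)'.$$

The last term integrates to zero. Converting $I_5$ in the same way, we obtain

$$I_5=9M,\qquad I_7=9H+216G.\tag{3.5}$$

# Part I. One spectrum

In [15] the expansion (3.4) is recovered from the spectrum under a non-coincidence hypothesis, which says that no other closed trajectories have lengths accumulating at $P$ from below. We cannot assume this of an unknown oval, so in Sections 4 and 5 we remove it. Sections 6 and 7 then identify the ellipse from the first few invariants.

## 4 Singularities of the wave trace near the perimeter

Call a bounded set of real numbers *thin* if, for every $\eta>0$, it can be covered by $O(\delta^{-\eta})$ intervals of length $\delta$ as $\delta\to0$. Yomdin's quantitative Sard theorem [24] states that the critical values of a $C^r$ function on a compact $n$-manifold can be covered by $O(\delta^{-n/r})$ such intervals. So the critical values of a $C^\infty$ function form a thin set.

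**Lemma 4.1.** *For each oval there is a thin set $Z$ such that every closed trajectory of length at most $P$ either is a $q$-orbit for some $q$ or has its length in $Z$.*

*Proof.* Let the trajectory have $n$ chords, of lengths $\ell_j$, starting at acute angles $\varphi_j$ with the boundary. Positivity of the curvature gives

$$\ell_j\asymp\varphi_j,\qquad|\log(\varphi_{j+1}/\varphi_j)|\le C\ell_j.$$

Since $\sum\ell_j\le P$, all the $\varphi_j$ are comparable, with a constant depending only on the oval.

If these angles are small enough, the trajectory runs round the boundary in one direction. Its length is then $P(1+O(\max\varphi_j^2))$ times its winding number. The winding number must be one, so the trajectory is an $n$-orbit.

Otherwise all chords are bounded below, and hence $n$ is bounded. The length is then a critical value of the perimeter function on $(\partial\Omega)^n$, at a point whose consecutive vertices are uniformly separated. We may modify this function where consecutive vertices are close, so as to make it $C^\infty$. Let $Z$ be the union of the critical values of these finitely many functions. ∎

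Put $J_q=(T_q-q^{-4},T_q+q^{-4})$. By (3.4), $T_{q+1}-T_q\asymp q^{-3}$. By (b), for large $q$ the interval $J_q$ lies in $(0,P)$, contains the lengths of all $q$-orbits, and contains the length of no $q'$-orbit with $q'\ne q$.

An interval of length $Q^{-4}$ meets at most one $J_q$ with $Q\le q\le2Q$, when $Q$ is large. Hence

$$\text{any thin set is disjoint from }J_q\text{ for a set of integers }q\text{ of density one.}\tag{4.1}$$

**Proposition 4.2.** *Let $q$ be large and $J_q\cap Z=\varnothing$. For either boundary condition, $w(t)$ is unbounded as $t\downarrow T_q$.*

Non-cancellation results of this type go back to [15, 21]. We give a proof because its form is needed again in Part II. It uses the multiple-reflection representation of [3].

*Proof.* **Step 1: moving the trace into the interior.** The only closed rays with lengths in $J_q$ are the $q$-orbits. They form a compact family of transversally reflected rays.

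Let $\delta$ be less than half their shortest chord. Choose $\psi\in C_c^\infty(\Omega)$ with $0\le\psi\le1$, and put $\chi=1-\psi$. We take $\chi$ supported in so thin a collar of the boundary that a $q$-orbit is in $\operatorname{supp}\chi$ only within time $\delta/3$ of a reflection.

No $q$-orbit lies in $\operatorname{supp}\chi$ at two times that differ by $\delta$. So $\operatorname{tr}[U(t-\delta)\chi U(\delta)\chi]$ is smooth on $J_q$. Expanding $\chi=1-\psi$ gives

$$w(t)\equiv2\operatorname{tr}[U(t)\psi]-\operatorname{tr}[U(t-\delta)\psi U(\delta)\psi]\pmod{C^\infty(J_q)}.\tag{4.2}$$

The right-hand side involves only propagation between interior points, and only rays close to $q$-orbits matter.

**Step 2: an oscillatory integral.** We use the time factor $e^{-i\lambda t}$ with $\lambda>0$. Let $\Pi_+$ and $\Pi_-$ be the microlocal Poisson operators that give, from its boundary values, a wave leaving or approaching the boundary. Let $\mathcal N_\pm$ be their inward normal derivatives at the boundary. These are pseudodifferential operators with principal symbols $\pm i\lambda\sin\varphi$.

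An incident wave with boundary values $g$ produces the reflected wave $\Pi_+Rg$, where

$$R_D=-1,\qquad R_N=-\mathcal N_+^{-1}\mathcal N_-.\tag{4.3}$$

The principal symbol of $R$ is thus the constant $-1$ or $1$.

At frequency $\lambda$ and distance $r$, the outgoing free kernel has leading term a constant times $\lambda^{1/2}r^{-1/2}e^{i\lambda r}$. To leading order $\Pi_+$ is twice the double layer potential. Its kernel therefore has leading term a constant times $\lambda^{1/2}\sin\varphi\,r^{-1/2}e^{i\lambda r}$.

It follows that the kernel of the $q$ times reflected wave is an oscillatory integral over $\lambda$ and the reflection points $\mathbf s=(s_1,\dots,s_q)$. Its phase is $-\lambda(t-r_0-\dots-r_q)$, where the $r_j$ are the lengths of the successive segments. Its amplitude is classical of order $(q+1)/2$, with leading term a fixed constant times a positive function.

By Egorov's theorem both operators in (4.2) have this form. Together they multiply the leading amplitude, on a ray starting at $z$, by $\psi(z)(2-\psi(z_\delta))\ge0$. Here $z_\delta$ is the position at time $\delta$.

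In the trace, $z$ lies near the chord from $s_q$ to $s_1$. Transversally to this chord, $r_0+r_q$ has a non-degenerate minimum. We apply stationary phase in that direction and then integrate along the chord. With $m=q/2$ this gives

$$w(t)\equiv\int_\Sigma\int_1^\infty e^{-i\lambda(t-L(\mathbf s))}\lambda^m\,a(\mathbf s,t,\lambda)\,d\lambda\,d\mathbf s.\tag{4.4}$$

Here $\Sigma\subset(\partial\Omega)^q$ is a small neighbourhood of the $q$-orbits, $L\le T_q$ is the perimeter of the polygon $\mathbf s$, and $a$ is a classical symbol of order zero. At the $q$-orbits, with $t=L$, the leading term of $a$ is a fixed non-zero constant times a positive function.

**Step 3: blow-up.** For $t>T_q$ we integrate over $\lambda$ and obtain

$$w(t)=c\int_\Sigma\frac{a_0(\mathbf s)\,d\mathbf s}{(t-L)^{m+1}}+O\Big(\int_\Sigma\frac{d\mathbf s}{(t-L)^{m}}\Big)+O(1).\tag{4.5}$$

Here $c\ne0$, and $a_0$ is continuous and is positive on the compact set $\{L=T_q\}$.

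Let $F(t)=\int_\Sigma(t-L)^{-m-1}d\mathbf s$. Integrating over a ball of radius $(t-T_q)^{1/2}$ about a maximum of $L$ shows that $F(t)\ge c'/(t-T_q)$ with $c'>0$. So the probability measures $F(t)^{-1}(t-L)^{-m-1}d\mathbf s$ concentrate on $\{L=T_q\}$ as $t\downarrow T_q$. The error terms in (4.5) are therefore $o(F)$, and $|w(t)|\asymp F(t)\to\infty$. ∎

## 5 An interlude: the Marvizi–Melrose invariants

Let $\Omega$ and $\widetilde\Omega$ be ovals with the same Dirichlet spectrum, or with the same Neumann spectrum. By (3.3) they have the same perimeter $P$. Call a large integer $q$ *admissible* if both $J_q$ and $\widetilde J_q$ are disjoint from $Z\cup\widetilde Z$. By (4.1), the admissible integers have density one.

**Proposition 5.1.** *For all large admissible $q$ we have $T_q=\widetilde T_q$. In particular, the two ovals have the same Marvizi–Melrose invariants.*

*Proof.* By Proposition 4.2, $T_q$ is a singular point of the common wave trace. By the Poisson relation it is the length of a closed trajectory in $\widetilde\Omega$. It does not lie in $\widetilde Z$, so it is the length of an $n$-orbit of $\widetilde\Omega$. Since $T_q\to P$, we have $n=n(q)\to\infty$.

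By (3.4),

$$(P-T_q)^{-1/2}=(24/\Lambda^3)^{1/2}q+O(q^{-1}).$$

By (b), the corresponding formula holds for $n$-orbits of $\widetilde\Omega$. Therefore

$$n(q)=rq+O(q^{-1}),\qquad r=(\widetilde\Lambda/\Lambda)^{3/2}.$$

There are infinitely many admissible pairs $q,q+1$. Along them the integers $n(q+1)-n(q)$ tend to $r$, so $r$ is a positive integer. Interchanging the ovals shows that $1/r$ is one too.

Hence $r=1$, and $n(q)=q$ for large admissible $q$. This gives $T_q\le\widetilde T_q$, and the reverse inequality follows by symmetry. Two asymptotic expansions that agree along an infinite sequence are identical. ∎

Together with (3.3)–(3.5), this shows that

$$\text{either spectrum of an oval determines }\ |\Omega|,\ P,\ H,\ \Lambda,\ M\text{ and }G.\tag{5.1}$$

## 6 Extremal properties of the Lamé function dn

Fix $0<k<1$ and write $K=K(k)$ and $\operatorname{dn}=\operatorname{dn}(\cdot,k)$. In this section all functions are real, $2K$-periodic and of class $H^1$, and integrals are over $[0,2K]$.

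We need three elementary facts about a variable modulus $l\in(0,1)$, with $l'=\sqrt{1-l^2}$.

First, the non-constant solutions of $u'^2=(a^2-u^2)(u^2-b^2)$, with $0<b<a$ and $u>0$, are

$$u=a\operatorname{dn}(a(x-x_0),l),\qquad l'=b/a.\tag{6.1}$$

Their least period is $2K(l)/a$.

Second,

$$K(l)\sqrt{2-l^2}=\sqrt2\int_0^{\pi/2}\Big(1+\frac{l^2}{2-l^2}\cos2\theta\Big)^{-1/2}d\theta\tag{6.2}$$

increases strictly from the value $\pi/\sqrt2$. To see this, pair $\theta$ with $\pi/2-\theta$ and use convexity.

Third, let $E(l)$ be the complete elliptic integral of the second kind. The mean of $\operatorname{dn}^2(\cdot,l)$ is $\tau=E(l)/K(l)\in(l'^2,1)$, and the mean of $\operatorname{dn}^{-2}(\cdot,l)$ is $\tau/l'^2$. The product of these means increases strictly with $l$, because the differentiation formulas in [17, §19.4] give

$$\frac{d}{dl}\log\frac{\tau}{l'}=\frac{(1-\tau)(\tau-l'^2)}{l\,l'^2\,\tau}>0.\tag{6.3}$$

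The first lemma is known from the Yamabe problem on $S^1\times S^3$ (see [20]). We include its short proof.

**Lemma 6.1.** *If $\int u^4=\int\operatorname{dn}^4$, then $\int(u'^2+V_0u^2)\ge\int(\operatorname{dn}'^2+V_0\operatorname{dn}^2)$.*

*Proof.* A minimiser exists by compactness, and we may take it non-negative. It satisfies $u''=V_0u-2cu^3$ with $c>0$, so it is smooth and positive.

It is not constant. Indeed, (6.2) gives $\pi^2/K^2<2V_0$. Adding a small multiple of $\cos(\pi x/K)$ to a constant therefore lowers the quotient $\int(u'^2+V_0u^2)\big/(\int u^4)^{1/2}$.

Its least period is $2K$. If it were $2K/j$ with $j\ge2$, then $u(x/j)$ would be a better competitor.

By the first integral of the equation, $\sqrt c\,u$ has the form (6.1) with $a^2(2-l^2)=V_0$. The condition $K(l)/a=K$ now reads

$$K(l)\sqrt{2-l^2}=K(k)\sqrt{2-k^2}.$$

Hence $l=k$ and $a=1$, and the constraint gives $c=1$. ∎

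**Lemma 6.2.** *If $u>0$ and $\int u^2\int u^{-2}\ge\int\operatorname{dn}^2\int\operatorname{dn}^{-2}$, then $\int(u'/u)^2\ge\int(\operatorname{dn}'/\operatorname{dn})^2$.*

*Proof.* Write $u=e^v$. The problem is unchanged when a constant is added to $v$, so $\int v'^2$ has a minimiser under the given constraint.

The minimiser is not constant, since $\int\operatorname{dn}^2\int\operatorname{dn}^{-2}>(2K)^2$. The constraint holds with equality, since otherwise $v$ could be multiplied by a number slightly less than one. The least period is $2K$, as in Lemma 6.1.

The Euler–Lagrange equation is

$$-v''=c\left(\frac{e^{2v}}{\int e^{2v}}-\frac{e^{-2v}}{\int e^{-2v}}\right).$$

Multiplying by $v$ and integrating shows that $c>0$. After adding a constant to $v$, the equation becomes $v''=-u^2+c_1u^{-2}$ with $c_1>0$. Its first integral is

$$u'^2=c_2u^2-u^4-c_1,$$

so $u$ has the form (6.1). Equality in the constraint and (6.3) give $l=k$. The period then gives $a=1$. ∎

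## 7 Identification of the ellipse from one spectrum

Let $\Omega$ be an oval with a non-trivial rotational symmetry, and suppose that it shares one spectrum with an ellipse. If the ellipse is a disc, then so is $\Omega$, by (3.3) and the isoperimetric inequality.

Otherwise we scale both domains so that (3.2) holds for the ellipse, whose quantities we mark with a subscript $0$. By (5.1),

$$\Lambda=4K,\qquad P=P_0,\qquad H=H_0,\qquad M=M_0,\qquad G=G_0.\tag{7.1}$$

The function $f$ of $\Omega$ has period $4K/j$ for some integer $j\ge2$. Thus $u(x)=f(2x/j)$ has period $2K$. It has the same distribution of values as $f$, and its derivative is multiplied by $2/j\le1$. So Lemmas 6.1 and 6.2, applied to $u$, give the same inequalities for $f$.

Since $H=H_0$, Lemma 6.1 gives

$$X+V_0S\ge X_0+V_0S_0.\tag{7.2}$$

Suppose that $S>S_0$. Then $SP>S_0P_0$, and Lemma 6.2 gives $Y\ge Y_0$. This contradicts $S+8Y=S_0+8Y_0$. Hence

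$$S\le S_0.\tag{7.3}$$

Integration by parts in (3.1) gives

$$\int V\,dx=Y+2S=\frac{M+15S}{8},\qquad\int V^2dx=G-5X+4H.$$

Consequently

$$\int(V-V_0)^2dx=G+4H-\tfrac14V_0M+V_0^2\Lambda-5X-\tfrac{15}4V_0S.$$

For the ellipse the left-hand side is zero. Subtracting that identity and using (7.1), we obtain

$$\int(V-V_0)^2dx=-5\big[(X+V_0S)-(X_0+V_0S_0)\big]-\tfrac54V_0(S_0-S).$$

By (7.2) and (7.3) the right-hand side is at most zero. So $V$ is constant, and $\Omega$ is an ellipse. It has the same area and perimeter as the given ellipse, and is therefore congruent to it.

# Part II. Two spectra

Symmetry was used in Part I only to shorten the period of $f$ before applying the lemmas of Section 6. When both spectra are known, those lemmas can be replaced by an exact variance identity.

## 8 A second family of invariants

For a $q$-orbit with reflection points $s_j$ and angles $\varphi_j$, put

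$$b=\sum_{j=1}^q\frac{\kappa(s_j)}{\sin^3\varphi_j}.$$

**Proposition 8.1.** *Under the hypotheses of Proposition 4.2, every limit point as $t\downarrow T_q$ of*

$$\frac{1}{w_D(t)}\,\frac{d}{dt}\big((-1)^qw_N(t)-w_D(t)\big)\tag{8.1}$$

*lies between the least and the greatest value of $b$ on the $q$-orbits of length $T_q$.*

*Proof.* We compute one more term of the symbol of $R_N$. Let $y$ be the distance from the boundary. Then

$$\Delta=\partial_y^2-\frac{\kappa}{1-\kappa y}\,\partial_y+\frac{1}{(1-\kappa y)^2}\,\partial_s^2+\frac{y\kappa_s}{(1-\kappa y)^3}\,\partial_s.$$

On waves leaving or approaching the boundary, $\partial_y$ acts as a tangential pseudodifferential operator with symbol $n_1+n_0+\cdots$. With $\xi$ dual to $s$, the terms of order two in (1.1) give

$$n_1=\pm i\big(\lambda^2-\xi^2(1-\kappa y)^{-2}\big)^{1/2}.$$

At $y=0$ this does not depend on $s$. There the terms of order one give $\partial_yn_1+2n_1n_0-\kappa n_1=0$. With $\xi=\lambda\cos\varphi$ we find, for both signs,

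$$n_0=\frac{\kappa}{2}+\frac{\kappa\xi^2}{2(\lambda^2-\xi^2)}=\frac{\kappa}{2\sin^2\varphi}.$$

By (4.3), the symbol of $R_N$ is therefore

$$\frac{i\lambda\sin\varphi-n_0}{i\lambda\sin\varphi+n_0}+O(\lambda^{-2})=1+\frac{i\kappa}{\lambda\sin^3\varphi}+O(\lambda^{-2}).$$

Use the same $\psi$ and $\delta$ in (4.2) for both boundary conditions. The two constructions then differ only in the $q$ reflection operators. By Egorov's theorem, $(-1)^qw_N-w_D$ has the form (4.4) with an amplitude of one order lower. On a $q$-orbit, its leading term is $ib/\lambda$ times that for $w_D$.

Differentiation in $t$ multiplies the leading term by $-i\lambda$. So the derivative in (8.1) satisfies (4.5), with the same $c$ as $w_D$, and with $a_0$ replaced by a continuous function equal to $ba_0$ on $\{L=T_q\}$. The conclusion follows from the concentration of the measures in Step 3 of the proof of Proposition 4.2. ∎

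We next find the behaviour of $b$ for large $q$. On the level curve $\zeta=\varepsilon^2$, regard $\varphi$ as a function of $(s,\varepsilon)$, and define

$$\mathcal C(\varepsilon)=\oint_{\zeta=\varepsilon^2}\kappa\cot\varphi\,ds.$$

Both $\mathcal A$ and $\varepsilon\,\mathcal C$ are smooth functions of $\varepsilon^2$.

The time element of the flow in (a) is

$$\left|\frac{\partial p}{\partial\zeta}\right|ds=\frac{\varphi_\varepsilon\sin\varphi}{2\varepsilon}\,ds,$$

so the period of the flow is $-\mathcal A'(\varepsilon)/(2\varepsilon)$. Let $\varepsilon_q\sim\Lambda/(2q)$ be the small positive solution of $q\varepsilon=-\mathcal A'(\varepsilon)/(2\varepsilon)$.

All angles of a $q$-orbit are comparable to $1/q$. By (a), the orbit is therefore within $O(q^{-\infty})$ of $q$ points on the curve $\zeta=\varepsilon_q^2$ that are spaced at equal times $\varepsilon_q$. The function $\varepsilon^3\kappa/\sin^3\varphi$ is smooth on these curves, uniformly in $\varepsilon$. The trapezoidal rule for periodic functions then gives, uniformly over all $q$-orbits,

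$$b=\frac1{2\varepsilon_q^2}\oint\frac{\kappa\,\varphi_\varepsilon}{\sin^2\varphi}\,ds+O(q^{-\infty})=-\frac{\mathcal C'(\varepsilon_q)}{2\varepsilon_q^2}+O(q^{-\infty}).\tag{8.2}$$

Now let two ovals have the same Dirichlet spectrum and the same Neumann spectrum. By Proposition 5.1 and (b), their functions $\mathcal A$ have the same Taylor series. Their numbers $\varepsilon_q$ thus differ by $O(q^{-\infty})$.

For large admissible $q$ they have the same $T_q$ and the same function (8.1). Proposition 8.1 and (8.2) show that their functions $\mathcal C'$ agree to infinite order along $\varepsilon_q\to0$. Since the expansion of $\mathcal C$ contains only odd powers,

$$\text{the two spectra determine the expansions of }\mathcal A\text{ and }\mathcal C\text{ at }\varepsilon=0.\tag{8.3}$$

## 9 Identification of the ellipse from two spectra

By (a), there are smooth functions $\alpha$ and $\beta$ on the boundary such that, on $\zeta=\varepsilon^2$,

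$$\sin\varphi=\varepsilon f\big(1+\alpha\varepsilon^2+\beta\varepsilon^4+O(\varepsilon^6)\big).\tag{9.1}$$

**Lemma 9.1.** *The function $\alpha$ is constant if and only if the oval is an ellipse.*

*Proof.* Parametrise the boundary as $\gamma(\sigma)$ by affine arc length, $d\sigma=f\,ds$. Then

$$|\gamma_\sigma|=1/f,\qquad\det(\gamma_\sigma,\gamma_{\sigma\sigma})=1,\qquad\gamma_{\sigma\sigma\sigma}=-\mu\gamma_\sigma,$$

where $\mu$ is the affine curvature. A closed convex curve has constant $\mu$ exactly when it is an ellipse.

Consider the chord $\mathbf c=\gamma(\tau)-\gamma(0)$. The values of $|\mathbf c|\sin\varphi/f$ at its two ends are, by Taylor's formula,

$$\det(\gamma_\sigma(0),\mathbf c)=\frac{\tau^2}{2}-\frac{\mu\tau^4}{24}-\frac{\mu_\sigma\tau^5}{60}+O(\tau^6),$$

$$\det(\mathbf c,\gamma_\sigma(\tau))=\frac{\tau^2}{2}-\frac{\mu\tau^4}{24}-\frac{\mu_\sigma\tau^5}{40}+O(\tau^6).$$

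Here $\mu$ and $\mu_\sigma$ are evaluated at $0$. So one step of the billiard map multiplies $\sin\varphi/f$ by $1-\mu_\sigma\tau^3/60+O(\tau^4)$.

On the other hand, $\varepsilon$ is preserved to infinite order, and $\tau=2\varepsilon/f+O(\varepsilon^2)$. By (9.1) the same factor is $1+\alpha_\sigma\tau\varepsilon^2+O(\varepsilon^4)$. Comparing the two expressions gives

$$\alpha_\sigma=-\frac{\mu_\sigma}{15f^2}.$$

So $\alpha$ is constant exactly when $\mu$ is. ∎

Substitute (9.1) into

$$1-\cos\varphi=\tfrac12\sin^2\varphi+\tfrac18\sin^4\varphi+\tfrac1{16}\sin^6\varphi+\cdots,$$

$$\cot\varphi=\frac1{\sin\varphi}-\tfrac12\sin\varphi-\tfrac18\sin^3\varphi-\cdots.$$

With $ds=f^{-2}dx$ and $\kappa\,ds=f\,dx$, we obtain

$$P-\mathcal A=\frac{\Lambda\varepsilon^2}{2}+\varepsilon^4\int\Big(\alpha+\frac{f^2}{8}\Big)dx+\varepsilon^6\int\Big(\frac{\alpha^2}{2}+\beta+\frac{\alpha f^2}{2}+\frac{f^4}{16}\Big)dx+O(\varepsilon^8),$$

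$$\mathcal C=\frac{\Lambda}{\varepsilon}-\varepsilon\int\Big(\alpha+\frac{f^2}{2}\Big)dx+\varepsilon^3\int\Big(\alpha^2-\beta-\frac{\alpha f^2}{2}-\frac{f^4}{8}\Big)dx+O(\varepsilon^5).$$

The two second coefficients together determine $\int\alpha\,dx$. The sum of the two third coefficients is

$$\frac32\int\alpha^2dx-\frac{H}{16}.$$

By (8.3) and (3.3), the two spectra therefore determine $\Lambda$, $\int\alpha\,dx$ and $\int\alpha^2dx$. In particular, they determine

$$\Lambda\int\alpha^2dx-\Big(\int\alpha\,dx\Big)^2.$$

By the Cauchy–Schwarz inequality and Lemma 9.1, this number vanishes exactly for ellipses. An oval that shares both spectra with an ellipse is thus an ellipse. As before, its area and perimeter show that it is congruent to the given one.

## 10 Summary of results

Let $\mathcal E$ be an ellipse of any eccentricity. Let $\Omega$ be a bounded convex plane domain with $C^\infty$ boundary of positive curvature.

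**Theorem 10.1** (Section 7). *Suppose that $\Omega$ is invariant under a non-trivial rotation. If $\Omega$ and $\mathcal E$ have the same Dirichlet spectrum, or the same Neumann spectrum, then they are congruent.*

**Theorem 10.2** (Section 9). *If $\Omega$ and $\mathcal E$ have the same Dirichlet spectrum and the same Neumann spectrum, then they are congruent.*

**Theorem 10.3** (Section 5). *Either spectrum of $\Omega$ determines all of its Marvizi–Melrose invariants, with no hypothesis on its length spectrum.*

These theorems do not settle Kac's question for ellipses in full. We have not treated domains whose curvature vanishes or changes sign, nor domains without rotational symmetry when only one spectrum is given.
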